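\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{inclaim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\CSP}{CSP}
\newcommand{\coCSP}{\operatorname{co-CSP}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pw}{pw}
\DeclareMathOperator{\tw}{tw}
\newcommand{\cc}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\rel}[1]{\mathit{#1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

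\begin{document}

\title{On Constraint Satisfaction Problems in Monotone L and NL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is conjectured that linear Datalog captures the constraint satisfaction problems (CSPs) in \cc{NL}, and that symmetric Datalog captures those in \cc{L}. Egri proved the first statement for CSPs solved by polynomial size monotone \emph{read-once} nondeterministic branching programs. We remove the read-once restriction and prove the monotone forms of both conjectures for every finite template. The complement of a CSP has polynomial size monotone nondeterministic branching programs if and only if it is definable in linear Datalog, and polynomial size monotone switching networks if and only if it is definable in symmetric Datalog. This remains true when an accepting path may test $n^{1-\delta}$ negated variables. We also show that the width of the Datalog program corresponds exactly to the exponents in the size bounds.

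The second part of the paper applies the method beyond CSPs. We determine, up to logarithmic factors, the monotone complexity of detecting a homomorphism from any fixed core, and we separate monotone \cc{NL} from monotone \cc{SAC^1} by a tight $n^{\Omega(\log n)}$ bound.
\end{abstract}

\section{Introduction}

For a finite relational structure $\bB$, called the template, the constraint satisfaction problem $\CSP(\bB)$ asks whether an input structure has a homomorphism to $\bB$. Each such problem is in \cc{P} or is \cc{NP}-complete \cite{Bul,Zhuk}. Much less is known about which templates give problems in \cc{NL} or in \cc{L}.

The proposed answers are phrased in terms of the complement $\coCSP(\bB)$ and two fragments of Datalog. Linear Datalog can be evaluated in \cc{NL}, and Dalmau \cite{Dal} conjectured that it defines $\coCSP(\bB)$ whenever this problem is in \cc{NL}. Egri, Larose and Tesson \cite{ELT} made the corresponding conjecture for symmetric Datalog and \cc{L}. Both fragments have combinatorial descriptions: the first corresponds to bounded pathwidth duality \cite{Dal}, and the second to the symmetric bounded pathwidth duality of Egri \cite{Egri}.

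The \cc{P}-complete problem \textsc{Horn-3Sat} is not definable in linear Datalog \cite{AC}, so Dalmau's conjecture implies $\cc{NL}\neq\cc{P}$. Egri \cite{Egri} therefore studied it in restricted models. He showed that if $\coCSP(\bB)$ has monotone read-once nondeterministic branching programs with $O(n^j)$ nodes, then it is definable in linear Datalog of width $(j,j+r)$, where $r$ is the largest arity. Similarly, he converted read-once linear Datalog programs of width $(j,k)$ that use a successor relation into ordinary ones of width $(j,k+j)$.

We strengthen these results in four ways (Theorem~\ref{main}, Corollaries~\ref{bp} and~\ref{poly}).
\begin{enumerate}
\item The read-once restriction is dropped, and the implication becomes an equivalence.
\item The same equivalence holds between symmetric Datalog and monotone switching networks, the undirected version of the model.
\item The size bound $O(n^j)$ is relaxed to $o((n/\log n)^{j+1})$. Arbitrary built-in relations can be eliminated from a Datalog program for $\coCSP(\bB)$ with no increase in width.
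\item Monotonicity is weakened. For the polynomial size equivalences it suffices that each accepted input has an accepting path with at most $n^{1-\delta}$ distinct negated variables, for some $\delta>0$.
\end{enumerate}
The original conjectures remain open. Removing the bound on negations altogether would prove $\cc{P}\not\subseteq\cc{NL/poly}$.

Monotone lower bounds are known for several individual templates: Horn clauses \cite{RM,CP}, linear equations \cite{GKRS}, and, for switching networks, directed reachability \cite{Pot}. Cavalar and Oliveira \cite{CO} classified the monotone circuit size and depth of all Boolean CSPs. Such bounds transfer to other templates by reductions. To reach \emph{every} template outside linear or symmetric Datalog in this way, however, one would need the algebraic conjectures of Larose and Tesson \cite{LT}. Despite progress \cite{BKW,Kaz}, these are unresolved (see the problem list in \cite{Bod}). Our proof uses no algebra. It also covers unrestricted Datalog and monotone circuits. There the qualitative statement can already be obtained from \cite{GGKS}, or from \cite{GKRS,BK}, and our contribution is the exact exponents.

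In the second part of the paper we consider other homomorphism-closed classes. For a fixed core $\bA$, we show that deciding whether $\bA$ maps to the input takes $n^{\pw(\bA)+1}$ arcs in a monotone nondeterministic branching program and $n^{\tw(\bA)+1}$ gates in a monotone circuit, up to logarithmic factors. The circuit bound for cliques is due to Alon and Boppana \cite{AB}, and analogous bounds for monotone \emph{arithmetic} computation are due to Komarath, Pandey and Rahul \cite{KPR}. We then prove $\cc{mNL}\neq\cc{mSAC^1}$ (see \cite{GS} for these classes). The arithmetic analogue is a theorem of Hrube\v{s} and Yehudayoff \cite{HY}, and we know of no earlier proof in the Boolean setting. Circuit depth cannot distinguish the two classes, since both have monotone depth $O(\log^2 n)$ and \cc{mNL} requires it \cite{KW}.

Several ingredients of the proof are borrowed. Placing a structure into a large input in many ways is the starting point of \cite{Egri}. Discarding a small set of negative inputs comes from the approximation method \cite{Raz,AB}, and is also used in lifting theorems \cite{GGKS,LMMPZ}. Lemma~\ref{count} is Rossman's sunflower argument \cite{Ros}, adapted to colorings. Eliminating negations by a random restriction follows Jukna and Lingas \cite{JL}. The new step is to bound the \emph{union} of all minimal certificates that a node has inside one random copy of the structure, rather than the size of each certificate. A node then becomes a single Datalog atom, and this is why linearity and symmetry are preserved.

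\section{Preliminaries}

\subsection{Basic Definitions}

We fix a finite vocabulary $\tau$ whose symbols have arities between $1$ and $r$. Structures are finite and nonempty, and $A$ is the domain of $\bA$. A \emph{fact} of $\bA$ is a pair $(R,\bt)$ with $\bt\in R^{\bA}$. A homomorphism is a map that sends facts to facts, and $\bA\to\bB$ means that one exists. We set $\coCSP(\bB)=\{\bA : \bA\not\to\bB\}$. A class $\cC$ is \emph{homomorphism-closed} if $\bA\in\cC$ and $\bA\to\bX$ imply $\bX\in\cC$. A structure is a \emph{core} if all its endomorphisms are injective.

For an injection $\varphi:A\to[n]=\{1,\dots,n\}$, let $\bA_\varphi$ be the structure with domain $[n]$ whose facts are the images of the facts of $\bA$. We call it a \emph{copy} of $\bA$. Throughout, $0\le j\le k$, $k\geq 1$, and $\log$ has base $2$.

\subsection{Datalog}

Our conventions follow \cite{Egri}. A Datalog program is a finite set of rules $h\leftarrow b_1\wedge\dots\wedge b_e$ with $e\ge0$. Each atom uses either a symbol of $\tau$ or an auxiliary predicate (an \emph{IDB}), and heads use IDBs. Variables range over the whole domain of the input. There is a nullary \emph{goal} IDB $G$, which we may assume occurs in no body.

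A \emph{derivation} for $\bA$ is a finite rooted tree of rules, each with values in $A$ assigned to its variables. The root has head $G$, every $\tau$-atom becomes a fact of $\bA$, and every IDB atom in a body is the head of a child, with the same argument values. The program \emph{accepts} $\bA$ if a derivation exists.

A program has \emph{width $(j,k)$} if its IDBs have arity at most $j$ and its rules have at most $k$ variables. It is \emph{linear} if each body has at most one IDB atom. It is \emph{symmetric} if it is linear and contains, with each rule that has an IDB atom in its body and a head other than $G$, the \emph{reverse} rule in which the two IDB atoms are exchanged. We refer to unrestricted, linear and symmetric as the three \emph{kinds} of programs.

A program \emph{with built-in relations} takes inputs with domain $[n]$. Its bodies may use further predicates whose interpretation depends only on $n$, in an arbitrary way. Successor is one example.

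\subsection{Path and Tree Decompositions}

A \emph{tree decomposition} of $\bA$ attaches a \emph{bag} of elements to each vertex of a tree. The elements of each fact must lie in a common bag, and the bags containing a given element must form a nonempty subtree. It is a \emph{$(j,k)$-path decomposition} if the tree is a path, the bags have size at most $k$, and adjacent bags share at most $j$ elements. The \emph{treewidth} $\tw(\bA)$ is the least $w$ for which bags of size $w+1$ suffice. The \emph{pathwidth} $\pw(\bA)$ is defined in the same way using paths.

\subsection{Canonical Programs}

Fix $\bB$. Take the goal $G$, and an IDB $I_Q$ for each $Q\subseteq B^i$ with $0\le i\le j$. A rule is \emph{valid} if it is a true implication in $\bB$ when $I_Q$ is read as $Q$ and $G$ as false. The \emph{canonical $(j,k)$-program} for $\bB$ consists of all valid rules on $k$ variables. The canonical linear program keeps the linear rules. The canonical symmetric program further discards each rule that needs a reverse but whose reverse is not valid. The following is standard \cite{FV,Dal}.

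\begin{lem}\label{unfold}
Suppose that a canonical $(j,k)$-program for $\bB$ accepts $\bA$. Then there is a structure $\bP$ with $\bP\to\bA$, $\bP\not\to\bB$ and $\tw(\bP)<k$. If the program is linear, $\bP$ has a $(j,k)$-path decomposition. In particular, $\bA\not\to\bB$.
\end{lem}
\begin{proof}
Give each rule occurrence in a derivation its own variables. Identify the arguments of each IDB atom in a body with the arguments of the head of the corresponding child. The resulting classes are the elements of $\bP$, and the $\tau$-atoms are its facts. The assigned values give $\bP\to\bA$. A homomorphism $\bP\to\bB$ would make $G$ true, because all rules are valid. The classes meeting one rule occurrence form a bag. Two adjacent bags can share only arguments of the IDB atom that joins them.
\end{proof}

\section{On CSPs in Monotone L and NL}

\subsection{Definitions}

We use one nonuniform model that includes all those mentioned above. A \emph{literal} for input size $n$ is a possible fact $(R,\bt)$ over $[n]$, or its negation.

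\begin{defn}[Ground Program]
A \emph{ground program} for input size $n$ has a finite set of \emph{nodes}, one of which is the \emph{goal}, and a finite set of \emph{rules}
\[ v\leftarrow u_1\wedge\dots\wedge u_e\wedge L \qquad (e\ge0). \]
Here $v$ is a node, the $u_i$ are nodes other than the goal, and the \emph{label} $L$ is a set of literals. A rule is \emph{active} on a structure $\bX$ with domain $[n]$ if all literals of its label are true in $\bX$. A \emph{derivation} of $v$ for $\bX$ consists, recursively, of an active rule with head $v$ and derivations of its nodes $u_i$. The program \emph{accepts} $\bX$ if the goal has a derivation. It accepts $\bX$ \emph{with $q$ negations} if some such derivation contains at most $q$ distinct negative literals.
\end{defn}

The \emph{fan-in} of a ground program is the largest $e$ that occurs. The program is \emph{linear} if its fan-in is at most $1$. It is \emph{symmetric} if it is linear and contains $u\leftarrow v\wedge L$ whenever it contains $v\leftarrow u\wedge L$ and $v$ is not the goal. It is \emph{monotone} if it has no negative literals.

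A family $(\Pi_n)$ \emph{defines} a class $\cC$ if each $\Pi_n$ accepts exactly the members of $\cC$ with domain $[n]$. It does so \emph{with $q(n)$ negations} if $\Pi_n$ accepts each of them with $q(n)$ negations. For such a family we write
\[ \lambda=\frac{n}{(q(n)+1)\log n}. \]
For a monotone family we take $q=0$, so $\lambda=n/\log n$.

\subsection{Examples}\label{examples}

A \emph{nondeterministic branching program} (nBP) is a directed graph with a start node and an accepting node, in which an arc may carry a literal. It accepts if some path from the start node to the accepting node carries only true literals. Its \emph{size} is the number of nodes. A \emph{switching network} is the same with an undirected graph. We turn an nBP into a linear ground program by taking a rule for each arc, a rule with empty body for the start node, and a rule deriving a new goal from the accepting node. A switching network likewise gives a symmetric ground program.

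Conversely, a linear ground program gives an nBP. Replace each rule by a path with one arc for each literal, or by an unlabeled arc if the label is empty. Rules with $e=0$ begin at a new start node. If the program is symmetric, directions can be forgotten, since every simple path from the start node to the goal still corresponds to a derivation.

A monotone circuit with gates of fan-in two gives a monotone ground program of fan-in two, with one node and at most two rules for each gate.

Finally, take a Datalog program of width $(j,k)$ with built-in relations. Instantiate its rules over $[n]$, keep the instances whose built-in atoms are true, and erase those atoms. This gives a monotone ground program of the same kind and of bounded fan-in, with $O(n^j)$ nodes and $O(n^k)$ rules.

\subsection{Main Results}

\begin{thm}\label{main}
Fix a finite structure $\bB$ and one of the three kinds. The following are equivalent, where all programs are of that kind and all families have bounded fan-in.
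\begin{enumerate}
\item A Datalog program of width $(j,k)$ defines $\coCSP(\bB)$.\label{c1}
\item A Datalog program of width $(j,k)$ with built-in relations defines $\coCSP(\bB)$.\label{c2}
\item Monotone ground programs with $O(n^j)$ nodes and $O(n^k)$ rules define $\coCSP(\bB)$.\label{c3}
\item For some function $q$, and for $n$ ranging over some infinite set, ground programs with $o(\lambda^{j+1})$ nodes and $o(\lambda^{k+1})$ rules define $\coCSP(\bB)$ with $q(n)$ negations.\label{c4}
\end{enumerate}
\end{thm}

For branching programs, only the nodes need to be counted.

\begin{coro}\label{bp}
If nBPs (switching networks) of size $o(\lambda^{j+1})$ define $\coCSP(\bB)$ with $q(n)$ negations, then $\coCSP(\bB)$ is definable in linear (symmetric) Datalog of width $(j,j+r)$.
\end{coro}

\begin{coro}\label{poly}
For a finite structure $\bB$, the following are equivalent.
\begin{enumerate}
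\item $\coCSP(\bB)$ is definable in linear (symmetric) Datalog.
\item $\bB$ has bounded pathwidth duality (symmetric bounded pathwidth duality).
\item Monotone nBPs (switching networks) of polynomial size define $\coCSP(\bB)$.
\item For some $\delta>0$, nBPs (switching networks) of polynomial size define $\coCSP(\bB)$ with $n^{1-\delta}$ negations.
\end{enumerate}
\end{coro}

All three statements follow from a theorem about a single ground program and a single pair of structures.

\begin{thm}\label{local}
For all $\beta,d\ge1$ there is a constant $K$ with the following property. Let $\bA$ and $\bB$ be structures with $|A|=s$ and $|B|=\beta$. Let $\Pi$ be a ground program for input size $n\ge2$, with $N$ nodes, $M$ rules and fan-in at most $d$. Suppose that $\Pi$ accepts no structure that maps to $\bB$, and accepts every copy of $\bA$ with $q$ negations. For $\ell\geq 0$ put
\[ \Lambda_\ell=\frac{n}{K(\beta+1)^{\ell}\,s^4\,(q+1)\log(nN)}. \]
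\begin{enumerate}
\item[(a)] If $N\le\Lambda_j^{j+1}$ and $M\le\Lambda_k^{k+1}$, then the canonical $(j,k)$-program for $\bB$ of the same kind as $\Pi$ accepts $\bA$.
\item[(b)] If $N\le\Lambda_j^{j+1}$, $\Pi$ is linear (symmetric), and each label has at most one literal, then the canonical linear (symmetric) $(j,j+r)$-program for $\bB$ accepts $\bA$.
\end{enumerate}
\end{thm}

We first describe the idea. We replace each element of $\bA$ by a block of many elements. Choosing one element from each block gives an input that $\Pi$ accepts. Coloring the blocks with elements of $B$ gives an input that $\Pi$ rejects. For each node $v$, we consider the minimal partial colorings that guarantee that $v$ is derived. After a few colorings are discarded, there are so few of these that a random copy of $\bA$ sees them on at most $j$ of its elements, simultaneously for all $v$. On that copy, $v$ behaves as a relation of arity at most $j$ over $B$, and every active rule becomes a valid Datalog rule.

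Until Theorem~\ref{local} is proved, we assume its hypotheses, including $N\le\Lambda_j^{j+1}$. We will take $K\ge2$. Since $N\geq 1$, we have $\Lambda_j\ge1$ and hence $n\ge 2s(q+1)$. Therefore
\begin{equation}\label{defm}
m:=\left\lfloor\frac{n}{2s(q+1)}\right\rfloor\ge\frac{n}{4s(q+1)}.
\end{equation}

\subsubsection{Removing Negations}

A system of \emph{blocks} is a family of pairwise disjoint $m$-element sets $V_a\subseteq[n]$, $a\in A$. Let $V$ be their union. As in \cite{Egri}, an \emph{embedder} is a map $\varphi$ with $\varphi(a)\in V_a$ for all $a\in A$. Let $U$ be the set of all facts that occur in $\bA_\varphi$ for some embedder $\varphi$. For a \emph{coloring} $c:V\to B$, let $\bX_c$ be the structure on $[n]$ whose facts are those $(R,\bt)\in U$ with $c(\bt)\in R^{\bB}$. Any extension of $c$ to $[n]$ is a homomorphism $\bX_c\to\bB$.

\begin{lem}\label{neg}
There are a system of blocks and a monotone ground program $\Pi'$, obtained from $\Pi$ by deleting rules and negative literals, such that:
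\begin{enumerate}
\item $\Pi'$ is of the same kind as $\Pi$, and each label involves at most $s$ elements, all in $V$;
\item $\Pi'$ accepts no structure $\bX_c$;
\item $\Pi'$ accepts $\bA_\varphi$ for at least half of the embedders $\varphi$.
\end{enumerate}
\end{lem}
\begin{proof}
For each injection $\varphi:A\to[n]$, fix an accepting derivation for $\bA_\varphi$ with at most $q$ distinct negative literals. Choose the blocks uniformly at random, and then choose an embedder $\varphi$ uniformly. Call $\varphi$ \emph{clean} if no fact negated in its derivation belongs to $U$.

Condition on $\varphi$, and let $(R,\bt)$ be a fact negated in its derivation. It is not a fact of $\bA_\varphi$. If all entries of $\bt$ lie in $\varphi(A)$, then $(R,\bt)\notin U$, because a fact of $U$ with all entries in $\varphi(A)$ is a fact of $\bA_\varphi$. Otherwise, fix an entry outside $\varphi(A)$. It lies in $V$ with probability
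\[ \frac{s(m-1)}{n-s}\le\frac{sm}{n}\le\frac1{2(q+1)}. \]
So $\varphi$ is clean with probability at least $1/2$. Fix blocks for which at least half of the embedders are clean.

Keep a rule if none of its negated facts is in $U$ and, for some embedder $\psi$, all its positive literals are facts of $\bA_\psi$. Erase the negative literals from the rules that are kept. Both operations depend only on the label, so symmetry is preserved, and the first property holds. The erased literals are true in every $\bX_c$. Hence an accepting derivation of $\Pi'$ for $\bX_c$ would give one of $\Pi$, which is impossible. Finally, all rules in the fixed derivation of a clean embedder are kept.
\end{proof}

\subsubsection{Minimal Patterns}

From now on, rules and derivations are those of $\Pi'$. A \emph{pattern} is a partial map from $V$ to $B$ whose domain has at most one element in each block. There are $(m\beta+1)^s$ patterns. We use the uniform probability measure on colorings, and set
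\[ \eps=\frac{1}{2N(m\beta+1)^s\beta^s}. \]
For a set $\Gamma$ of colorings, a node $v$ and a pattern $\pi$, define
\[ \Gamma(v,\pi)=\{c\in\Gamma : c\text{ extends }\pi,\text{ and }v\text{ has no derivation for }\bX_c\}. \]

\begin{lem}\label{closure}
There is a set $\Gamma$ such that every pattern extends to a member of $\Gamma$, and every set $\Gamma(v,\pi)$ is empty or has measure greater than $\eps$.
\end{lem}
\begin{proof}
Start with all colorings. While some $\Gamma(v,\pi)$ is nonempty and has measure at most $\eps$, remove it from $\Gamma$. That set is empty from then on, so each pair $(v,\pi)$ is used at most once. The total measure removed is at most $N(m\beta+1)^s\eps=\beta^{-s}/2$. The extensions of any one pattern have measure at least $\beta^{-s}$.
\end{proof}

\begin{defn}[Forcing]
Fix $\Gamma$ as in Lemma~\ref{closure}. A pattern $\pi$ \emph{forces} $v$ if $\Gamma(v,\pi)=\emptyset$. It is \emph{minimal for $v$} if it forces $v$ and no proper restriction of it does.
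\end{defn}

A pattern forces $v$ if and only if it extends a pattern that is minimal for $v$. By Lemmas~\ref{neg} and~\ref{closure}, no pattern forces the goal. To count minimal patterns we use the following inequality.

\begin{thm}[Janson; see {\cite[Theorem 2.14]{JLR}}]\label{janson}
Let $\cF$ be a nonempty family of nonempty subsets of a finite set. Let $Y$ contain each element independently with probability $p>0$. Put $\mu=\sum_{D\in\cF}p^{|D|}$ and $\Delta=\sum p^{|D\cup D'|}$, where the second sum is over ordered pairs of intersecting members of $\cF$, including those with $D=D'$. Then the probability that $Y$ contains no member of $\cF$ is at most $\exp(-\mu^2/(2\Delta))$.
\end{thm}

\begin{lem}\label{count}
Let $\eta=4s^2\beta^2\ln(1/\eps)$. For each node $v$, pattern $\kappa$ and integer $w\ge0$, at most $\eta^w$ patterns minimal for $v$ extend $\kappa$ by exactly $w$ elements.
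\end{lem}
\begin{proof}
Put $t=4s\ln(1/\eps)$, and note that $t\ge s$. A pattern \emph{agrees} with a map $b:A\to B$ if, for every $a$, it takes the value $b(a)$ on any element of $V_a$ in its domain.

\begin{inclaim}
If $\kappa$ agrees with $b$, then at most $(\beta t)^w$ patterns that are minimal for $v$ and agree with $b$ extend $\kappa$ by exactly $w$ elements.
\end{inclaim}
\begin{proof}[Proof of Claim]
We use induction on $w$, for all $\kappa$ at once. The cases $w=0$ and $w>s$ are trivial, so let $1\le w\le s$. The patterns $\pi$ being counted are determined by the sets $\dom\pi\setminus\dom\kappa$. Let $\cF$ be the family of these sets, and suppose that $|\cF|>(\beta t)^w$. A set of size $i\ge1$ lies in at most $(\beta t)^{w-i}$ members of $\cF$, by induction applied to $\kappa$ extended to that set according to $b$.

For a random coloring $c$, let $Y=\bigcup_a\{x\in V_a : c(x)=b(a)\}$. Apply Theorem~\ref{janson} with $p=1/\beta$. We have $\mu=|\cF|\beta^{-w}>t^w$. Grouping pairs by their intersection gives
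\[
\Delta\le|\cF|\sum_{i=1}^w\binom wi(\beta t)^{w-i}\beta^{-(2w-i)}
=\mu t^w\bigl((1+1/t)^w-1\bigr)\le\mu t^w\,\frac{2w}{t},
\]
where the last step uses $w\le t$. So $Y$ contains no member of $\cF$ with probability at most $\exp(-t/(4w))\le\eps$.

If $c\in\Gamma(v,\kappa)$, then $Y$ contains no member of $\cF$, since otherwise $c$ would extend a pattern that forces $v$. Thus $\Gamma(v,\kappa)$ has measure at most $\eps$, and it is empty by Lemma~\ref{closure}. So $\kappa$ forces $v$. But $\kappa$ is a proper restriction of a pattern minimal for $v$, a contradiction.
\end{proof}

There are at most $(s\beta)^w$ ways to choose the blocks of the $w$ new elements and their colors. For each choice, all the corresponding extensions of $\kappa$ agree with a common $b$. The total is therefore at most $(s\beta\cdot\beta t)^w=\eta^w$.
\end{proof}

Given an embedder $\varphi$ and a node $v$, define $J_v\subseteq A$ by
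\[ \varphi(J_v)=\bigcup\{\dom\pi : \pi\text{ is minimal for }v\text{ and }\dom\pi\subseteq\varphi(A)\}. \]
For a rule $\sigma$, let $E_\sigma$ be the set of those $a$ for which $\varphi(a)$ occurs in the label of $\sigma$. Let $J_\sigma$ be the union of $E_\sigma$ and the sets $J_v$ for all nodes $v$ of $\sigma$. The next lemma is the key step.

\begin{lem}\label{junta}
Let $\ell\geq0$ and $\theta_\ell=(d+2)(\beta+1)^\ell\eta$. For any node $v$ and any rule $\sigma$, each of the events $|J_v|>\ell$ and $|J_\sigma|>\ell$ has probability at most $(4\theta_\ell/m)^{\ell+1}$ over a uniformly random embedder.
\end{lem}
\begin{proof}
We treat $J_\sigma$. The proof for $J_v$ is the same with one node and no label. We may assume $4\theta_\ell\le m$. Let $\cD$ consist of the domains of the patterns minimal for one of the at most $d+1$ nodes of $\sigma$, together with the at most $s$ singletons of elements in its label. The family $\cD$ does not depend on $\varphi$, and $\varphi(J_\sigma)$ is the union of its members that are contained in $\varphi(A)$.

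Let $W\subseteq V$ with $|W|\le\ell$, and let $w\ge1$. A pattern has at most $(\beta+1)^\ell$ possible restrictions to $W$. By Lemma~\ref{count}, the number of $D\in\cD$ with $|D\setminus W|=w$ is at most
\begin{equation}\label{step}
(d+1)(\beta+1)^\ell\eta^w+s\le\theta_\ell^{\,w}.
\end{equation}

Suppose that $|J_\sigma|>\ell$. Select members $D_1,D_2,\dots$ of $\cD$ inside $\varphi(A)$ so that $D_i$ adds $w_i\ge1$ new elements, and stop as soon as the union has size $w>\ell$. For a given $w$, there are at most $2^{w-1}$ sequences $(w_1,w_2,\dots)$ with sum $w$. For each of them, \eqref{step} allows at most $\theta_\ell^{\,w}$ sequences $(D_1,D_2,\dots)$, since the union before each step has size at most $\ell$. A fixed set of size $w$ lies in $\varphi(A)$ with probability at most $m^{-w}$. Hence
\[ \Pr[\,|J_\sigma|>\ell\,]\le\frac12\sum_{w>\ell}\left(\frac{2\theta_\ell}{m}\right)^w\le\left(\frac{2\theta_\ell}{m}\right)^{\ell+1}.\qedhere \]
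\end{proof}

\subsubsection{Constructing the Datalog Derivation}

\begin{proof}[Proof of Theorem~\ref{local}]
We have $\ln(1/\eps)=O(s\log(nN))$, with a constant depending only on $\beta$. By \eqref{defm}, we can therefore choose $K=K(\beta,d)\geq2$ so that $4\theta_\ell/m\le1/(5\Lambda_\ell)$ for all $\ell$.

We begin with (a). By Lemma~\ref{junta}, the probability that $|J_v|>j$ for some node or $|J_\sigma|>k$ for some rule is at most
\[ N(5\Lambda_j)^{-(j+1)}+M(5\Lambda_k)^{-(k+1)}\le 2/5. \]
By Lemma~\ref{neg}, we can fix an embedder $\varphi$ such that $\Pi'$ accepts $\bA_\varphi$, all $|J_v|\le j$, and all $|J_\sigma|\le k$.

Each map $b:A\to B$ gives a pattern $\pi_b=b\circ\varphi^{-1}$ with domain $\varphi(A)$. Put
\[ S_v=\{b\in B^A : \pi_b\text{ forces }v\}. \]
Every minimal pattern for $v$ that $\pi_b$ extends has its domain inside $\varphi(J_v)$. So membership of $b$ in $S_v$ depends only on $b|_{J_v}$. If $v$ is the goal, then $S_v$ and $J_v$ are empty.

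Let $\sigma$ be a rule $v\leftarrow u_1\wedge\dots\wedge u_e\wedge L$ that is active on $\bA_\varphi$. Then $\varphi^{-1}(L)$ is a set of facts of $\bA$, whose elements form the set $E_\sigma$. Let $C$ be the set of maps $b\in B^A$ that send all these facts to facts of $\bB$. We claim that
\begin{equation}\label{incl}
S_{u_1}\cap\dots\cap S_{u_e}\cap C\subseteq S_v.
\end{equation}
Indeed, let $b$ belong to the left side, and let $c\in\Gamma$ extend $\pi_b$. Each $u_i$ has a derivation for $\bX_c$, because $\pi_b$ forces $u_i$. The facts of $L$ lie in $U$ and are sent by $c$ to facts of $\bB$, so $\sigma$ is active on $\bX_c$. Thus $v$ has a derivation for $\bX_c$. This shows that $\pi_b$ forces $v$.

Now introduce a variable $x_a$ for each $a\in A$, and fix an order on $A$. Suppose that membership in $S\subseteq B^A$ depends only on the coordinates in $J=\{a_1<\dots<a_i\}$, where $i\le j$. Write $[S,J]$ for the atom $I_Q(x_{a_1},\dots,x_{a_i})$, where $Q=\{(b(a_1),\dots,b(a_i)) : b\in S\}$. This atom is true under the assignment $x_a\mapsto b(a)$ exactly when $b\in S$. Let $\alpha_v$ be $G$ if $v$ is the goal, and $[S_v,J_v]$ otherwise. Let $L^*$ be the conjunction of the facts in $\varphi^{-1}(L)$, with each $a$ replaced by $x_a$. We translate $\sigma$ into
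\begin{equation}\label{rule}
\alpha_v\leftarrow\alpha_{u_1}\wedge\dots\wedge\alpha_{u_e}\wedge L^*.
\end{equation}
This rule has at most $|J_\sigma|\le k$ variables, it is valid by \eqref{incl}, and it is linear if $\sigma$ is. Suppose that $\Pi'$ is symmetric, $e=1$, and $v$ is not the goal. Then the reverse of $\sigma$ is also an active rule, so the reverse of \eqref{rule} is valid too. In all cases, \eqref{rule} belongs to the appropriate canonical program, up to renaming variables.

Translate every rule of an accepting derivation for $\bA_\varphi$, and assign the value $a$ to each $x_a$. The result is a derivation of the canonical program for $\bA$. This proves (a).

For (b), take the union bound over nodes only. We obtain $\varphi$ such that $\Pi'$ accepts $\bA_\varphi$ and all $|J_v|\le j$. Every rule has $|E_\sigma|\le r$, so for an active rule with $e=0$ the translation \eqref{rule} has at most $j+r$ variables. Consider an active rule $\sigma$ of the form $v\leftarrow u\wedge L$. Let $J'=J_u\cap(J_v\cup E_\sigma)$, and let $S'$ be the set of maps that agree on $J'$ with some member of $S_u$. Then
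\begin{equation}\label{chain}
S_u\cap C\subseteq S'\cap C\subseteq S_v\cap C.
\end{equation}
The first inclusion is immediate. For the second, let $b\in S'\cap C$ agree on $J'$ with $b'\in S_u$. Let $b''$ equal $b'$ on $J_u$ and $b$ elsewhere. Then $b''\in S_u$, and $b''$ agrees with $b$ on $J_v\cup E_\sigma$. Hence $b''\in C$, so $b''\in S_v$ by \eqref{incl}, and therefore $b\in S_v$.

By \eqref{chain}, we may use the two valid rules
\[ [S',J']\leftarrow\alpha_u\wedge L^*,\qquad \alpha_v\leftarrow[S',J']\wedge L^* \]
in place of \eqref{rule}. Their variables are indexed by $J_u\cup E_\sigma$ and $J_v\cup E_\sigma$ respectively, so each has at most $j+r$ of them. If $\Pi'$ is symmetric, then $S_v\cap C\subseteq S_u$. This follows from \eqref{incl} for the reverse rule, or from $S_v=\emptyset$ if $v$ is the goal. The three sets in \eqref{chain} are then equal, so the required reverse rules are valid. We conclude as in (a).
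\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implication \eqref{c1}$\Rightarrow$\eqref{c2} is trivial, \eqref{c2}$\Rightarrow$\eqref{c3} was shown in Section~\ref{examples}, and \eqref{c3}$\Rightarrow$\eqref{c4} holds with $q=0$.

Assume \eqref{c4}, and fix $\bA\not\to\bB$. No copy of $\bA$ maps to $\bB$, so all copies are accepted with $q(n)$ negations. For large $n$ we have $N\le n^{j+1}$, so $\log(nN)\le(j+2)\log n$. Hence $\Lambda_j,\Lambda_k\ge\gamma\lambda$ for a constant $\gamma>0$ that does not depend on $n$. Theorem~\ref{local}(a) thus applies for all large $n$ in the given set, and the canonical $(j,k)$-program accepts $\bA$. By Lemma~\ref{unfold}, that program defines $\coCSP(\bB)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{bp} and~\ref{poly}]
Corollary~\ref{bp} follows by the same argument from Theorem~\ref{local}(b). In Corollary~\ref{poly}, the equivalence of (1) and (2) is due to Dalmau \cite{Dal} and Egri \cite{Egri}. The conversions in Section~\ref{examples} give (1)$\Rightarrow$(3), and (3)$\Rightarrow$(4) is trivial. Under (4) we may assume $\delta\le1$, and then $\lambda\ge n^\delta/(2\log n)$. So Corollary~\ref{bp} applies for a sufficiently large $j$.
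\end{proof}

\section{On Homomorphism-Closed Classes}

\subsection{Definitions}

Let $\cC$ be homomorphism-closed. A core $\bA\in\cC$ is a \emph{minimal core} of $\cC$ if $\bX\in\cC$ and $\bX\to\bA$ imply $\bA\to\bX$. Following \cite{Egri}, a member of $\cC$ is \emph{critical} if no proper substructure is in $\cC$. It is \emph{split-minimal} if no nonempty sequence of splits produces a member of $\cC$, where a split divides the occurrences of one element between two elements, each receiving at least one.

\subsection{An Example}

Egri \cite{Egri} proved that if $\cC$ is defined by a read-once program of either of his two types, then its critical split-minimal members have bounded pathwidth. This statement does depend on the read-once restriction. Consider the linear program
\begin{align*}
\rel{Down}(x)&\leftarrow\rel{Root}(x) & \rel{Down}(z)&\leftarrow\rel{Up}(y)\wedge\rel{Left}(x,y)\wedge\rel{Right}(x,z)\\
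\rel{Down}(y)&\leftarrow\rel{Down}(x)\wedge\rel{Left}(x,y) & \rel{Up}(x)&\leftarrow\rel{Up}(z)\wedge\rel{Right}(x,z)\\
\rel{Up}(x)&\leftarrow\rel{Down}(x)\wedge\rel{Leaf}(x) & G&\leftarrow\rel{Up}(x)\wedge\rel{Root}(x).
\end{align*}
On a complete binary tree with its root and leaves marked, the only derivation is the depth-first traversal. It uses every fact, so the tree is critical. Splitting disconnects the tree, and each component maps to a proper substructure of the tree. A derivation stays within one component, so the tree is also split-minimal. These trees have unbounded pathwidth. Without the read-once restriction, we obtain a bound for minimal cores instead.

\subsection{Main Results}

\begin{thm}\label{homclosed}
Let $\cC$ be homomorphism-closed, and suppose that condition \eqref{c4} of Theorem~\ref{main} holds with $\cC$ in place of $\coCSP(\bB)$.
\begin{enumerate}
\item[(a)] For each $\bB\notin\cC$, the canonical $(j,k)$-program for $\bB$ of the given kind accepts every member of $\cC$.
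\item[(b)] Every minimal core of $\cC$ has treewidth less than $k$. If the ground programs are linear, it has a $(j,k)$-path decomposition.
\end{enumerate}
\end{thm}

\begin{coro}\label{pattern}
Fix a core $\bA$ of treewidth at least $1$, and consider the problem of deciding whether $\bA\to\bX$ for inputs $\bX$ with domain $[n]$. The least number of arcs in a monotone nBP for it is $\Omega((n/\log n)^{\pw(\bA)+1})$ and $O(n^{\pw(\bA)+1})$. The least size of a monotone circuit of fan-in two for it is $\Omega((n/\log n)^{\tw(\bA)+1})$ and $O(n^{\tw(\bA)+1})$.
\end{coro}

We need the following case of the restricted duality theorem of Ne\v{s}et\v{r}il and Ossona de Mendez, which holds for every class of structures whose Gaifman graphs have bounded expansion.

\begin{thm}[\cite{NO}]\label{dual}
Let $k\geq1$, and let $\bF$ be a connected structure with at least two elements. There is a finite structure $\bD$ such that $\bF\not\to\bD$, and every $\bP$ with $\tw(\bP)<k$ satisfies $\bF\to\bP$ or $\bP\to\bD$.
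\end{thm}

\begin{proof}[Proof of Theorem~\ref{homclosed}]
Let $\bA\in\cC$ and $\bB\notin\cC$. Every copy of $\bA$ is in $\cC$, and no structure that maps to $\bB$ is. So (a) follows from Theorem~\ref{local}(a), exactly as in the proof of Theorem~\ref{main}.

For (b), call a structure \emph{narrow} if it has a decomposition of the asserted type. Suppose that a minimal core $\bA$ is not narrow. Disjoint unions of narrow structures are narrow, so some connected component $\bF$ of $\bA$ is not narrow. In particular, $|F|\geq2$. Take $\bD$ from Theorem~\ref{dual}, and let $\bB$ be the direct product $\bA\times\bD$. Then $\bB\to\bA$, while $\bA\not\to\bB$ because $\bF\not\to\bD$. By minimality, $\bB\notin\cC$.

Part (a) and Lemma~\ref{unfold} give a narrow $\bP$ with $\bP\to\bA$ and $\bP\not\to\bB$. Thus $\bP\not\to\bD$, and so there is a homomorphism $g:\bF\to\bP$. Compose $g$ with the map $\bP\to\bA$, and extend the result by the identity on the other components of $\bA$. This is an endomorphism of the core $\bA$, so $g$ is injective. Pulling the bags of $\bP$ back along $g$ shows that $\bF$ is narrow, a contradiction.
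\end{proof}

\begin{proof}[Proof of Corollary~\ref{pattern}]
The structure $\bA$ is a minimal core of $\{\bX : \bA\to\bX\}$. If either lower bound failed, then along an infinite set of $n$ we would have monotone ground programs with $o((n/\log n)^{k+1})$ nodes and rules. They would be linear with $k=\pw(\bA)$ in the first case, and of fan-in two with $k=\tw(\bA)$ in the second. Theorem~\ref{homclosed}(b) with $j=k$ rules out both.

For the upper bounds, root an optimal decomposition and use one IDB for each bag. It states that an assignment to the bag extends to a homomorphism on the part of $\bA$ at or below that bag. Adjacent bags communicate through a further IDB on their intersection, so each rule uses only the variables of one bag. The grounded program has no cyclic dependencies, and it is linear for a path rooted at one end. It converts to a circuit or an nBP of the stated size.
\end{proof}

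Our last application lets $\bA$ grow with $n$. Here \cc{mNL} is the class of functions with monotone nBPs of polynomial size. The class \cc{mSAC^1} consists of the functions with monotone circuits of polynomial size and logarithmic depth, in which AND gates have fan-in two and OR gates have unbounded fan-in. Repeated squaring shows that $\cc{mNL}\subseteq\cc{mSAC^1}$.

Take a vocabulary with unary symbols $\rel{Ax}$ and $\rel{Neg}$ and a ternary symbol $\rel{Imp}$. For a structure $\bX$, define
\[ H_0=\rel{Ax}^{\bX},\qquad H_{i+1}=H_i\cup\{x : (y,z,x)\in\rel{Imp}^{\bX}\text{ for some }y,z\in H_i\}. \]
For $\bX$ with domain $[n]$, let $f_n(\bX)=1$ if and only if $H_{\lceil\log n\rceil}$ meets $\rel{Neg}^{\bX}$. Thus $f_n$ asks whether a Horn formula has a refutation of logarithmic depth.

\begin{thm}\label{sac}
The family $(f_n)$ is in \cc{mSAC^1} and has monotone nBPs of size $n^{O(\log n)}$. For each fixed $0<\delta\le1$, every nBP that computes $f_n$ with $n^{1-\delta}$ negations has size $n^{\Omega(\log n)}$. In particular, $\cc{mNL}\neq\cc{mSAC^1}$.
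\end{thm}
\begin{proof}
The recursion for $H_i$ is a circuit of the required form. Unfolding it gives a monotone formula, and hence a monotone nBP, of size $n^{O(\log n)}$.

Let $\bB$ have domain $\{0,1\}$, with $\rel{Ax}^{\bB}=\{1\}$, $\rel{Neg}^{\bB}=\{0\}$ and $\rel{Imp}^{\bB}=\{0,1\}^3\setminus\{(1,1,0)\}$. Then $\bX\to\bB$ if and only if no $H_i$ meets $\rel{Neg}^{\bX}$. Let $\bT_h$ be the complete binary tree of height $h$. Its leaves are in $\rel{Ax}$, its root is in $\rel{Neg}$, and $\rel{Imp}$ contains $(y,z,x)$ when $y$ and $z$ are the left and right children of $x$.

\begin{inclaim}
If $\bP\to\bT_h$ and $\bP\not\to\bB$, then $\pw(\bP)\ge\lfloor h/2\rfloor$.
\end{inclaim}
\begin{proof}[Proof of Claim]
Let $g:\bP\to\bT_h$ be a homomorphism, and compute the sets $H_i$ in $\bP$. We show by induction on $i$ that for each $x\in H_i$ there is a map $e$ from the subtree rooted at $g(x)$ to $P$ that preserves $\rel{Ax}$ and $\rel{Imp}$, sends $g(x)$ to $x$, and satisfies $g\circ e=\mathrm{id}$. If $x\in H_0$, then $g(x)$ is a leaf and this is clear. If $x$ is added because of $(y,z,x)$, then $g(y)$ and $g(z)$ are the children of $g(x)$, and we combine the maps for $y$ and $z$.

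Since $\bP\not\to\bB$, some such $x$ is in $\rel{Neg}^{\bP}$, and then $g(x)$ is the root. So there is an injective homomorphism $\bT_h\to\bP$. It remains to recall that the complete binary tree of height $h$ has pathwidth at least $\lfloor h/2\rfloor$. This follows by induction from the fact that a tree with three branches of pathwidth at least $p$ at one vertex has pathwidth at least $p+1$ \cite{EST}.
\end{proof}

Let $n$ be large, and put $h=\lfloor(\delta/10)\log n\rfloor$ and $j=\lfloor h/2\rfloor-3$. By the Claim and Lemma~\ref{unfold}, the canonical linear $(j,j+3)$-program for $\bB$ does not accept $\bT_h$. An nBP for $f_n$ accepts every copy of $\bT_h$ and rejects every structure that maps to $\bB$. By Theorem~\ref{local}(b) with $r=3$, the associated ground program has $N>\Lambda_j^{j+1}$ nodes.

We may assume $N\le n^{\log n}$, so that $\log(nN)\le2\log^2n$. Moreover, $s\le2n^{\delta/10}$, $(\beta+1)^j=3^j\le n^{\delta/10}$ and $q+1\le2n^{1-\delta}$. Therefore
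\[ \Lambda_j\ge\frac{n^{\delta/2}}{64K\log^2n}\ge n^{\delta/3}, \]
and $N>n^{\delta(j+1)/3}=n^{\Omega(\log n)}$.
\end{proof}

\end{document}
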